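# A Cauchy integral for convex domains: the $L^p$-theory without smoothness or curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded convex domain in $\mathbb C^n$ we construct an explicit Cauchy integral, with holomorphic kernel, that projects $L^p$ of the boundary onto the Hardy space. It is bounded for $1<p\le 2+1/n$, and for all $1<p<\infty$ when $n=2$.

A counter-example shows that some upper restriction on $p$ is necessary for every $n\ge3$.

## 1. Introduction

Our aim is to show that convexity alone, with no further hypothesis on the boundary, suffices for an $L^p$-theory of Cauchy integrals in $\mathbb C^n$.

In one variable the Cauchy integral of a Lipschitz domain is bounded on $L^p$, by Calderón [C] and Coifman, McIntosh and Meyer [CMM]. For $n\ge2$, Lanzani and Stein [LS1] proved the same for the Cauchy-Leray integral of a strongly $\mathbb C$-linearly convex domain of class $C^{1,1}$. They then showed in [LS3] that it is unbounded, for every $p$, on the domains
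$$|z_2|^2+x_1^2+y_1^4<1\qquad\text{and}\qquad |z_2|^2+|x_1|^m+y_1^2<1\quad(1<m<2).$$
Both are convex. One is led to ask whether flatness and lack of smoothness obstruct only this particular kernel, or whether they can prevent a convex domain from having any bounded Cauchy integral. Our answer (Theorem 2) is:

*Every bounded convex domain in $\mathbb C^n$ has a Cauchy integral with holomorphic kernel that is bounded on $L^p(bD,d\sigma)$ for $1<p\le2+1/n$. In $\mathbb C^2$ it is bounded for all $1<p<\infty$.*

Corners, points of infinite type and analytic discs in the boundary are all allowed. In the other direction (Theorem 11), for each $n\ge3$ there is a convex domain with no bounded projection onto $H^p$ when $p>3+4/(n-2)$. The best upper endpoint for $n\geq3$ is not determined here.

The idea is as follows. We apply the classical Cauchy integral on each complex line through an interior point. The result is not holomorphic across these lines, and we correct it by a Berndtsson-Andersson kernel [BA] that averages over all supporting hyperplanes. The main task is an $L^2$ inequality for the absolute value of this kernel. At a suitably chosen scale the domain is almost a cylinder over a real convex body, and there the inequality follows from a Schur test. A tent-space argument, modelled on Coifman, Meyer and Stein [CMS], then returns us to the boundary.

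The closest earlier results assume smoothness together with curvature or finite type. Besides [LS1], see [KS] and [LS2] for strongly pseudoconvex domains, [H] for complex ellipsoids, and [MS] for the Szegő projection of smooth convex domains of finite type. Counter-examples for the Cauchy-Leray integral on $L^2$ go back to [BL]. Our real model operator is a weighted relative of the Hilbert matrix of a convex set, introduced in [BP] and considered further in [Ba]; no priority is claimed for its unweighted form.

## 2. The geometry of $D$; a reproducing kernel

Let $D\subset\mathbb C^n$ be bounded, open and convex, and put $N=2n$. After a translation and a dilation, $\mathbb B\subset D\subset R\,\mathbb B$, where $\mathbb B$ is the unit ball. Implied constants may depend on $n$, $R$ and the Lebesgue exponents. The letter $C$ denotes constants depending only on $n$ and on an exponent $s$ that will be fixed in terms of $n$. Constants $C_R$ may also depend on $R$.

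Write $\langle\xi,u\rangle=\sum\xi_ju_j$ and $\xi\cdot u=\operatorname{Re}\langle\xi,u\rangle$. For $\xi\neq0$ the affine function
$$\ell_\xi(x)=\sup_{y\in D}\xi\cdot(y-x)$$
is positive on $D$. For $z,w\in D$ set
$$m_w(u)=\sup_\xi\frac{|\xi\cdot u|}{\ell_\xi(w)},\qquad |u|_w=\sup_\xi\frac{|\langle\xi,u\rangle|}{\ell_\xi(w)},\qquad \theta(z,w)=\inf_\xi\frac{\ell_\xi(z)}{\ell_\xi(w)}.$$
Thus $m_w(u)\le|u|_w\le m_w(u)+m_w(iu)$. The unit balls of the two norms are the Macbeath region $M_w=(D-w)\cap(w-D)$ and
$$E_w=\{u:\ w+\lambda u\in D\text{ for all }|\lambda|\le1\}.$$
Let $v(w)=|E_w|$ be the volume of $E_w$.

If the ray from $w$ through $z$ leaves $D$ at $b$, then $\theta(z,w)=|b-z|/|b-w|$. Hence
$$\theta(z,w)=\theta(z,x)\,\theta(x,w)\qquad\text{for }x\in[w,z].\tag{1}$$
Put $\delta(z)=\theta(z,0)$. Then $\delta(t\zeta)=1-t$ for $\zeta\in bD$, and $\delta(w)\mathbb B\subset E_w$. We shall constantly use the following consequence of the definitions:
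$$\frac{\ell_\xi(z)}{\ell_\xi(w)},\quad\frac{\delta(z)}{\delta(w)},\quad\frac{|u|_w}{|u|_z},\quad\frac{m_w(u)}{m_z(u)}\quad\text{all lie in }\ [\,\theta(z,w),\ 1+m_w(z-w)\,].\tag{2}$$
Let $B_a(w)=w+aE_w$ and $B(w)=B_{1/2}(w)$. For $z\in B_a(w)$ the ratios in (2) lie in $[1-a,1+a]$.

The objects $\ell_\xi,m_w,M_w,\theta$ make sense for any bounded open convex $Y\subset\mathbb R^d$. When necessary we mark them with a superscript $Y$. Put $\Xi_w=\{\xi:\ell_\xi(w)<1\}$. Up to closure, the polar of $M_w$ is the convex hull of $\Xi_w\cup-\Xi_w$, which lies in $\Xi_w-\Xi_w$. So John's theorem and the Rogers-Shephard inequality $|K-K|\le\binom{2d}d|K|$ give
$$|\Xi_w|\gtrsim|M_w|^{-1}.\tag{3}$$

Let $\mu_w$ be the probability measure on $\mathbb C^n$ proportional to $e^{-2\ell_\xi(w)}d\xi$. Define
$$g(z,w)=\int e^{\langle\xi,z-w\rangle}d\mu_w(\xi),\qquad q_j(z,w)=\int_0^1\!\!\int\xi_j\,e^{t\langle\xi,z-w\rangle}d\mu_w(\xi)\,dt.$$
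Since $|e^{t\langle\xi,z-w\rangle}|\le e^{\ell_\xi(w)}$, these functions are smooth on $D\times D$ and holomorphic in $z$. Also $g=1+\langle q,z-w\rangle$. For an integer $\kappa\ge3n+2$ put
$$K(z,w)=\frac{\kappa!}{(\kappa-n)!\,\pi^n}\;g(z,w)^{\kappa-n}\det\Big(\frac{\partial q_j}{\partial\bar w_k}\Big).$$

**Proposition 1.** *We have*
$$|K(z,w)|\lesssim v(w)^{-1}(1+|z-w|_w)^{n-\kappa}.\tag{4}$$
*Moreover $F(z)=\int_DK(z,w)F(w)\,dw$ whenever $F$ is holomorphic near $\overline D$.*

*Proof.* Fix $w$ and choose real linear coordinates in which $M_w$ lies between the balls of radii $1$ and $\sqrt N$. In the dual coordinates $\ell_\xi(w)\ge|\xi|$, and $\int e^{-2\ell_\xi(w)}d\xi\approx1$ by (3).

Let $u=z-w$ and $f(\xi)=e^{-\ell_\xi(z)-\ell_\xi(w)}$. Then $|g|\approx|\int f(\xi)e^{-i\xi\cdot(iu)}d\xi|$. Since $f\le e^{-(|\xi|+|\xi\cdot u|)/2}$, we get $|g|\lesssim(1+m_w(u))^{-1}$. Next, $f$ is log-concave, so its variation on any line is twice its maximum there. With $f\le e^{-|\xi|}$ this gives $\|\nabla f\|_1\lesssim1$, and integration by parts yields $|g|\lesssim m_w(iu)^{-1}$. Therefore
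$$|g|\lesssim(1+|u|_w)^{-1}.$$

The operator $\bar\partial_w$ acts only on the density of $\mu_w$, so
$$\sum_{j,k} a_j\bar b_k\frac{\partial q_j}{\partial\bar w_k}=\int_0^1\!\!\int\langle\xi,a\rangle\,\overline{\Big(\langle\xi,b\rangle-\int\langle\cdot,b\rangle\,d\mu_w\Big)}\,e^{t\langle\xi,u\rangle}d\mu_w\,dt.$$
For $a,b\in E_w$ this is $\lesssim\int(1+\ell_\xi(w))^2e^{\ell_\xi(w)}d\mu_w$. By homogeneity in $\xi$, that integral depends only on $n$. Thus the determinant is $O(1/v(w))$, and (4) follows.

Now fix $z$, and let $\Omega\Subset D$ be smoothly bounded with $z\in\Omega$. The formula of Berndtsson and Andersson [BA], with weight $g^\kappa$, states that
$$F(z)=\int_\Omega KF\,dw+\sum_{k=0}^{n-1}c_k\int_{b\Omega}F\,g^{\kappa-k}\,\frac{\beta\wedge(\bar\partial\beta)^{n-1-k}\wedge(\bar\partial\sum q_jdw_j)^k}{|w-z|^{2(n-k)}},$$
where $\beta=\partial_w|w-z|^2$ and the $c_k$ are constants. By (2) we have $g=O(\delta(w))$, and we have just seen that $\bar\partial q=O(\delta(w)^{-2})$. So the boundary terms tend to zero along a smooth convex exhaustion of $D$. ∎

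We record one more use of $\mu_w$. By homogeneity $\int\ell_\xi(w)\,d\mu_w=n$. Put
$$\lambda_w(u)=-\frac1n\int\langle\xi,u\rangle\,d\mu_w,\qquad L_w(x)=\frac1n\int\ell_\xi(x)\,d\mu_w=1+\operatorname{Re}\lambda_w(x-w).$$
In the coordinates above, $\mu_w$ has density $\lesssim e^{-2|\xi|}$, so thin slabs have small mass. Hence $\int|\langle\xi,u\rangle|\,d\mu_w\gtrsim|u|_w$. Integrating $|\langle\xi,u\rangle|\le\ell_\xi(x)|u|_x$, we obtain
$$|\lambda_w(u)|\le L_w(x)|u|_x,\qquad |u|_w\lesssim L_w(x)|u|_x\qquad(x\in D).\tag{5}$$

## 3. The Cauchy integral

Let $\sigma$ be surface measure on $bD$. Let $H^p(bD)$ be the closure in $L^p(bD,d\sigma)$ of the functions holomorphic near $\overline D$.

Radial projection of $bD$ onto the sphere is bi-Lipschitz. So $\sigma$ is comparable to the average of arc length on the curves $bD\cap\mathbb Ce$, $|e|=1$. For $f\in L^1(bD)$ we may therefore define, on almost every line $\mathbb Ce$,
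$$\tilde f(w)=\frac1{2\pi i}\int_{\{\lambda:\ \lambda w\in bD\}}\frac{f(\lambda w)}{\lambda-1}\,d\lambda .$$
With $\mathcal RF(w)=\frac d{dt}\big(tF(tw)\big)\big|_{t=1}$, our integral is
$$\mathbf C f(z)=\int_0^1\!\!\int_DK(tz,w)\,\mathcal R\tilde f(w)\,dw\,dt.\tag{6}$$

For $z$ in a compact set, (2) and (4) give $K(z,w)=O(\delta(w)^{\kappa-3n})$. Also $\int_D\delta^2|\mathcal R\tilde f|\lesssim\|f\|_1$. By Fubini's theorem,
$$\mathbf Cf(z)=\int_{bD}\mathbf C(z,\zeta)f(\zeta)\,d\sigma(\zeta),$$
with a kernel that is holomorphic in $z$ and bounded for $z$ in compact sets.

If $f$ is the restriction of a function $F$ holomorphic near $\overline D$, then $\tilde f=F$. Proposition 1 then gives
$$\mathbf Cf(z)=\int_0^1\mathcal RF(tz)\,dt=F(z).\tag{7}$$

**Theorem 2.** *Fix $\kappa$ sufficiently large, depending only on $n$. Suppose that $1<p\le2+1/n$, or that $n=2$ and $1<p<\infty$. Then*
$$\Big\|\sup_{0\le t<1}|\mathbf Cf(t\,\cdot)|\Big\|_{L^p(bD)}\le A_{n,p,R}\,\|f\|_{L^p(bD)}.$$
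*The radial limits of $\mathbf Cf$ exist almost everywhere, and they define a bounded projection of $L^p(bD)$ onto $H^p(bD)$.*

Since one projection serves for all these exponents, we have at once:

**Corollary 3.** *If $p_0,p_1$ are as in Theorem 2, $0<t<1$ and $1/p=(1-t)/p_0+t/p_1$, then $[H^{p_0}(bD),H^{p_1}(bD)]_t=H^p(bD)$.*

## 4. The real model

**Proposition 4.** *Let $Y\subset\mathbb R^d$ be bounded, open and convex. Let $0\le s<1/2$ and $A\ge2$. The kernel*
$$|M_w|^{-1}\,\theta(z,w)^{-s}\,\mathbf 1\{m_w(z-w)\le A\}$$
*defines an operator on $L^2(Y)$ of norm at most $C_{d,s}A^d$.*

*Proof.* We use triangular coordinates, as in Knothe [K]. Consider the set $\Sigma=\{(x,\xi):x\in Y,\ \ell_\xi(x)<1\}$. Its fibres $Y_\xi\subset Y$ and $\Xi_x$ are bounded, open and convex. For $(x,\xi)\in\Sigma$ define the intervals
$$I_k=\{x_k':\ x'\in Y_\xi,\ x'_j=x_j\text{ for }j>k\},\qquad J_k=\{\xi_k':\ \xi'\in\Xi_x,\ \xi'_j=\xi_j\text{ for }j<k\}.$$
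Let $a_k=\operatorname{dist}(x_k,bI_k)/|I_k|$ and $b_k=\operatorname{dist}(\xi_k,bJ_k)/|J_k|$. Integrating in the orders $x_1,\dots,x_d$ and $\xi_d,\dots,\xi_1$ shows that, for $\gamma<1$,
$$\int_{Y_\xi}\prod_k\frac{a_k^{-\gamma}}{|I_k|}\,dx=\int_{\Xi_x}\prod_k\frac{b_k^{-\gamma}}{|J_k|}\,d\xi=\Big(\frac{2^\gamma}{1-\gamma}\Big)^d.\tag{8}$$

For $x',\xi'$ as in the definitions of $I_k,J_k$,
$$(\xi'_k-\xi_k)(x_k'-x_k)=(\xi'-\xi)\cdot(x'-x)=\ell_{\xi'}(x)+\ell_\xi(x')-\ell_{\xi'}(x')-\ell_\xi(x)<2.$$
Let one variable approach the farther endpoint of its interval, and move the other in the same direction. This gives $|I_k||J_k|\max(a_k,b_k)\le4$.

Put $U=\prod a_k$, and choose $\epsilon>0$ with $2s+\epsilon<1$. Then
$$U^{-s}\le2^d\Big(\prod_k\frac{a_k^{-2s-\epsilon}}{|I_k|}\Big)^{1/2}\Big(\prod_k\frac{b_k^{\epsilon-1}}{|J_k|}\Big)^{1/2}.$$
By Cauchy-Schwarz and (8), the operator $T_s$ with kernel $U^{-s}\mathbf 1_\Sigma$ is bounded from $L^2(dx)$ to $L^2(d\xi)$.

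Next we claim that $\theta(x,w)\ge U(x,\xi)$ for $x,w\in Y_\xi$. Start with $y^d=w$. Suppose that $y^k\in Y_\xi$ agrees with $x$ in the coordinates $j>k$. In the closure of this section of $Y_\xi$, take a point whose $k$-th coordinate is the endpoint of $I_k$ on the other side of $x_k$. A convex combination $y^{k-1}$ of the two points has $k$-th coordinate $x_k$, and gives $y^k$ weight at least $a_k$. In the end $x=y^0=tw+(1-t)y$, with $t\ge U$ and $y\in\overline Y$. This proves the claim.

Finally, if $m_w(z-w)\le A$ and $\xi\in(1+A)^{-1}\Xi_w$, then $z,w\in Y_\xi$. So the kernel of $T_0^*T_s$ at $(w,z)$ is at least $(1+A)^{-d}|\Xi_w|\,\theta(z,w)^{-s}$. Now apply (3). ∎

## 5. The $L^2$ inequality

We return to $D$. For $A\ge2$ and $0<\tau\le1$ let
$$k_{A,\tau}(w,z)=v(w)^{-1}\,\mathbf 1\{|z-w|_w\le A,\ \ \tau/A\le\theta(z,w)\le A\tau\}.$$
On its support $|z-w|_z\le A^2/\tau$. It also follows from (2) that
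$$k_{A,\tau}(w,z)\le C\,k_{4A,\tau}(w',z')\qquad\text{if }w'\in B(w),\ z'\in B(z).\tag{9}$$
In this section the norm of a kernel means its operator norm on $L^2(D)$.

**Proposition 5.** *For $0<s<1/2$, the norm of $k_{A,\tau}$ is at most $A^C\tau^s$.*

The difficulty is that $E_w$ may be much smaller than $M_w$. We first localize, by the shifted-grid device familiar from the theory of asymptotic dimension.

**Lemma 6.** *For each $\Lambda\ge2$ there are at most $C$ countable Borel partitions of $D$ with these properties.*

*(a) If $|z-w|_w\le\Lambda$ and $|z-w|_z\le\Lambda$, then $z$ and $w$ lie in a common piece of some partition.*

*(b) If $z$ and $w$ lie in a common piece, then $|z-w|_w\le\Lambda^C$.*

*Proof.* There are $2^k$ translates of the grid of side $4\rho$ in $\mathbb R^k$ such that any two points at distance at most $\rho$ share a cube in one of them.

We claim that the Euclidean norms on $\mathbb R^d$ admit $C_d$ countable labellings with two properties: $\Lambda$-equivalent norms share a label in some labelling, and norms sharing a label are $\Lambda^{C_d}$-equivalent. Argue by induction on $d$, writing
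$$\|u\|^2=r^{-2}(u_1+b\cdot u')^2+(\|u'\|')^2.$$
If two norms are $\Lambda$-equivalent, so are their quotient norms $\|\cdot\|'$. Moreover
$$|\log(r/\tilde r)|\le\log\Lambda,\qquad|(b-\tilde b)\cdot u'|\le\Lambda\tilde r\|u'\|'.$$
Conversely, these three conditions with $\Lambda^C$ in place of $\Lambda$ imply $\Lambda^{C'}$-equivalence.

Label a norm first by a label of $\|\cdot\|'$ and by a grid interval containing $\log r$, with $\rho=\log\Lambda$. For each such pair of labels fix representatives $\|\cdot\|'_*$ and $r_*$. Complete the label by a grid cube containing $b$, using orthonormal coordinates for the dual of $\|\cdot\|'_*$ and $\rho=\Lambda^Cr_*$. This proves the claim.

Now label $w\in D$ by the inertia ellipsoid of $E_w$, which is comparable to $E_w$ and continuous in $w$. Subdivide each class by grids with $\rho=\Lambda^C$, in orthonormal coordinates for a representative of that class. ∎

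For $1\le j\le N$ define
$$s_j(w)=\min_{\dim_{\mathbb R}V=j}\ \max_{0\ne u\in V}\frac{m_w(u)}{|u|_w},$$
and put $s_0=0$. These numbers increase with $j$, and $s_N\ge1/2$. Let $W(\epsilon,\eta)$ be the set of $w$ such that $s_j(w)\le\eta$ and $s_{j+1}(w)\ge\epsilon$ for some $0\le j<N$.

**Lemma 7.** *Let $0<s<1/2$ and $0<\epsilon<1$. There is $C$ such that, if $\eta\le(\epsilon\tau/A)^C$, then the kernel $\mathbf 1_{W(\epsilon,\eta)}(w)\,k_{A,\tau}(w,z)$ has norm at most $(A/\epsilon)^C\tau^s$.*

*Proof.* We may fix $j$; call the corresponding set $W_j$. By Lemma 6, with $\Lambda=A^2/\tau$, it suffices to treat the kernel restricted to $P\times P$ for a single piece $P$. Choose $L=\Lambda^C$ so that $|x-y|_x\le L-1$ on $P$. By (2), the corresponding norms at any two points of $P$ are $L$-equivalent.

Fix $w_*\in P\cap W_j$, and a real subspace $V$ of dimension $j$ on which $m_{w_*}\le\eta|\cdot|_{w_*}$. Let $\pi$ be the orthogonal projection onto $V^\perp$, and put
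$$Q=w_*+2LE_{w_*},\qquad Y=\pi(D\cap Q),\qquad\eta'=4\eta L^2.$$
By hypothesis we may assume $\eta'\le\epsilon\tau/10$.

Let $w\in P$. Then $w+E_w\subset D\cap Q$, so $\pi E_w\subset M^Y_{\pi w}$. Also $m_w\le\eta'|\cdot|_w$ on $V$, and
$$m_w(x-x')\le\eta'\qquad\text{if }x,x'\in Q,\ \pi x=\pi x'.\tag{10}$$
It follows that
$$\theta^Y(\pi x,\pi w)\le\theta(x,w)+\eta'\qquad(x\in D\cap Q).\tag{11}$$
Indeed, if $0<t<\theta^Y(\pi x,\pi w)$, there is $y\in D\cap Q$ such that $x'=tw+(1-t)y$ has $\pi x'=\pi x$. Then $t\le\theta(x',w)\le\theta(x,w)+m_w(x-x')$.

We claim further that
$$M^Y_{\pi w}\subset(2/\epsilon)\,\pi E_w\qquad(w\in P\cap W_j).\tag{12}$$
Take $u$ with $|u|_w=1/2$ that minimizes $|\cdot|_w$ on $u+V$. The space $V+\mathbb Ru$ contains a vector $y\ne0$ with $m_w(y)\ge\epsilon|y|_w$. This vector is not in $V$, so we may scale it to have $y-u\in V$. Then $|y|_w\ge1/2$ and $|y-u|_w\le2|y|_w$. Thus $m_w(u)\ge(\epsilon-2\eta')/2$.

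Since $m_w(u)=1-\min_\pm\theta(w\pm u,w)$, and likewise in $Y$, (11) gives
$$m^Y_{\pi w}(\pi u)\ge m_w(u)-\eta'\ge\epsilon/4.$$
This proves (12).

Now fix $y,y'\in Y$, and consider the kernel as an operator between the fibres $\pi z=y'$ and $\pi w=y$. By (11) it vanishes unless
$$m_y^Y(y'-y)\le A,\qquad\theta^Y(y',y)\le2A\tau.$$
By (10) and (2), the sets $E_w$ with $w\in P$ and $\pi w=y$ agree within a factor $2$. So the fibre operator is dominated by a convolution on $V$. Its norm is
$$\lesssim A^N\frac{|E_w\cap V|}{|E_w|}\lesssim\frac{A^N}{|\pi E_w|}\lesssim\frac{(A/\epsilon)^N}{|M_y^Y|},$$
by (12). Minkowski's inequality and Proposition 4 on $Y$ finish the proof. ∎

*Proof of Proposition 5.* Fix $s<s'<1/2$ and a large number $b$. Define
$$\epsilon_0=1/4,\qquad\tau_i=(\epsilon_i/A)^b,\qquad\epsilon_{i+1}=\tau_i^b\qquad(0\le i\le N).$$
For each $w$, one of the $N+1$ intervals $(\epsilon_{i+1},\epsilon_i]$ contains none of the numbers $s_j(w)$. Call its index $i(w)$. For $i=i(w)$ we have, by (2),
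$$B(w)\subset W^i:=W(\epsilon_i/3,\,3\epsilon_{i+1}).$$
Put
$$S(w,z)=\sum_{i=0}^N\tau_i^{-s}\,\mathbf 1_{W^i}(w)\,k_{4A,\tau_i}(w,z),\qquad S_0=\tau_N^{-s}\,k_{4A/\tau_N,\,1}.$$
For large $b$, Lemma 7 with exponent $s'$ gives
$$\|S\|\le\sum_i(12A/\epsilon_i)^C(\epsilon_i/A)^{b(s'-s)}.$$
This tends to zero as $b\to\infty$, uniformly in $A\ge2$. Once $b$ is fixed, (2) and Schur's test give $\|S_0\|\le A^C$.

Suppose that $|z-w|_w\le A$. We construct a chain starting at $x_0=w$. If $\theta(z,x_k)\ge\tau_{i(x_k)}$, stop. Otherwise choose $x_{k+1}\in[x_k,z]$ with $\theta(x_{k+1},x_k)=\tau_{i(x_k)}$. By (1) the process stops at some $x_l$, and
$$\theta(z,w)\ge\tau_N\prod_{k<l}\tau_{i(x_k)}.$$
If $x=z+t(w-z)$ with $0<t\le1$, then $\ell_\xi(x)\ge t\ell_\xi(w)$. So $|z-x_k|_{x_k}\le A$ for all $k$.

Let $y_0=w$, and let $y_k\in B(x_k)$ for $k\ge1$. By (9),
$$S(y_k,y_{k+1})\ge C^{-1}\tau_{i(x_k)}^{-s}/v(x_k),\qquad S_0(y_l,z)\ge C^{-1}\tau_N^{-s}/v(x_l).$$
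Multiply these inequalities and integrate over $y_1,\dots,y_l$. We obtain
$$\frac{\mathbf 1\{|z-w|_w\le A\}}{v(w)\,\theta(z,w)^s}\le\sum_{l\ge0}C_0^{\,l+1}\,(S^lS_0)(w,z),$$
where $C_0$ depends only on $n$. Choose $b$ so that $C_0\|S\|\le1/2$. The left side then has norm at most $A^C$, and it dominates $(A\tau)^{-s}k_{A,\tau}$. ∎

## 6. Mixed norms

In the coordinates $z=t\zeta$, $\zeta\in bD$, we have $dz=t^{N-1}dt\,d\nu(\zeta)$ with $\nu\approx\sigma$. Put $d\omega=dz/\delta(z)$ and
$$\mathcal S\varphi(\zeta)=\Big(\int_0^1|\varphi(t\zeta)|^2\,\frac{t^{N-1}dt}{1-t}\Big)^{1/2},\qquad\|\varphi\|_{X^r}=\|\mathcal S\varphi\|_{L^r(\nu)}.$$
Thus $X^2=L^2(\omega)$, and for $1<r<\infty$ the spaces $X^r$ and $X^{r'}$ are dual with respect to $\omega$. Consider the mutually adjoint operators
$$H_{A,\tau}\varphi(w)=\int k_{A,\tau}(w,z)\varphi(z)\,dz,\qquad H^*_{A,\tau}G(z)=\int k_{A,\tau}(w,z)\frac{\delta(z)}{\delta(w)}G(w)\,dw.$$

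**Proposition 8.** *For $p$ as in Theorem 2 there is $c=c(n,p)>0$ such that*
$$\|H^*_{A,\tau}\|_{X^p\to X^p}\lesssim A^C\tau^c.$$
*The exponent $C$ does not depend on $p$.*

For the proof we introduce shadows and tents:
$$P_a(w)=\{\zeta\in bD:\ [0,\zeta]\text{ meets }B_a(w)\},\qquad T(w)=\{z\in D:\ [0,z]\text{ meets }B(w)\}.$$
Write $P(w)=P_{1/2}(w)$. Since $\delta(w)\mathbb B\subset E_w$, both $P(w)$ and $T(w)$ lie in $w+C_RE_w$.

If $Q$ is a symmetric convex set containing $\delta(w)\mathbb B$, then
$$\nu\big(bD\cap(w+Q)\big)\lesssim|Q|/\delta(w).\tag{13}$$
Indeed, the points $t\zeta$ with $\zeta\in bD\cap(w+Q)$ and $0<1-t<\delta(w)/2$ lie in $w+(1+R)Q$. In the other direction, $\delta\le2\delta(w)$ on $B_a(w)$. So for each fixed $a\le1/2$,
$$\nu(P_a(w))\approx v(w)/\delta(w).$$

We need two covering properties.

**(i)** *If $P(w)$ meets $P(w')$ and $\delta(w')\le2\delta(w)$, then $P(w')\subset w+C_RE_w$.*

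Some $x'\in B(w')$ is within Euclidean distance $O(\delta(w))$ of $P(w)$. Hence $|x'-w|_w\lesssim1$, and $E_{w'}\subset2E_{x'}\subset C_RE_w$. This gives (i).

**(ii)** *Let $a=1/(20R)$. If $P_a(w)$ meets $P_a(w')$ and $\delta(w')\le(1+a)\delta(w)$, then $w'\in T(w)$.*

Take $x=t\zeta\in B_a(w)$ and $x'=t'\zeta\in B_a(w')$, so that $w'\in B_{2a}(x')$. If $t<t'$, then $(t/t')E_{x'}\subset E_x$, and so $(t/t')w'\in B_{2a}(x)\subset B(w)$. If $t'\le t$, then $t-t'=\delta(x')-\delta(x)\le4a\delta(w)$. Thus $x'\in B_{5aR}(w)$, and $w'\in B(w)$.

**Lemma 9.** *Let $U_0,U$ be positive linear operators such that $U_0\varphi(x)\lesssim U\varphi(y)$ for $\varphi\ge0$ and $y\in B(x)$. Suppose that $\|U\|_{X^2\to X^2}\le\alpha$, and that for all $w_0\in D$*
$$\int_{T(w_0)}|U\varphi|^2d\omega\le\beta^2\,\nu(P(w_0))\,\|\varphi\|^2_{X^\infty}.\tag{14}$$
*Then $\|U_0\|_{X^r\to X^r}\lesssim\alpha^{2/r}\beta^{1-2/r}$ for $2<r<\infty$.*

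*Proof.* Define
$$\mathcal T\psi(\zeta)=\sup_{P(w)\ni\zeta}\Big(\frac1{\nu(P(w))}\int_{T(w)}|\psi|^2d\omega\Big)^{1/2},\qquad\mathcal Mh(\zeta)=\sup_{P(w)\ni\zeta}\hat h(w),$$
where $\hat h(w)$ is the $\nu$-average of $|h|$ over $P(w)$.

Vitali's selection argument, with (i) and (13), shows that $\mathcal M$ is of weak type $(1,1)$. Disjoint shadows have tents that are disjoint apart from the origin. So the same argument shows that $\mathcal T$ maps $X^2$ to weak $L^2$. By (14) and Marcinkiewicz interpolation,
$$\|\mathcal TU\varphi\|_r\lesssim\alpha^{2/r}\beta^{1-2/r}\|\varphi\|_{X^r}.$$

Let $\varphi\ge0$ and $\psi=U\varphi$. Let $h\ge0$ be a function on $bD$, extended to be constant on rays. Averaging the hypothesis over $y\in B_{1/4}(x)$ gives
$$\int(\mathcal SU_0\varphi)^2h\,d\nu=\int(U_0\varphi)^2h\,d\omega\lesssim\int\psi^2\,\hat h\,d\omega.$$
By Vitali's selection and (ii), the set $\{\hat h>\lambda\}$ is covered by tents $T(w_i)$ with $\hat h(w_i)>\lambda$ and with disjoint shadows $P_a(w_i)$. Therefore
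$$\int_{\hat h>\lambda}\psi^2d\omega\le\sum_i\nu(P(w_i))\inf_{P(w_i)}(\mathcal T\psi)^2\lesssim\int_{\mathcal Mh>\lambda}(\mathcal T\psi)^2d\nu.$$
Integration in $\lambda$ gives
$$\int\psi^2\hat h\,d\omega\lesssim\int(\mathcal T\psi)^2\mathcal Mh\,d\nu\lesssim\|\mathcal T\psi\|_r^2\,\|h\|_{(r/2)'}.$$
The lemma follows by duality. ∎

The next lemma is where two dimensions are special. Put $\mathcal L=A\log(4/\tau)$.

**Lemma 10.** *Let $n=2$ and $z\in D$. The set*
$$\mathcal W_A(z)=\{w:\ |z-w|_w\le A,\ \theta(z,w)\ge\tau/A\}$$
*splits into $O(\mathcal L^C)$ classes, in each of which $|w-w'|_w\lesssim A^3$. In particular $\int k_{A,\tau}(w,z)\,dw\lesssim\mathcal L^C$.*

*Proof.* Use a Hermitian norm $\|\cdot\|$ comparable to $|\cdot|_z$, and its dual. To each $w$ associate $u=w-z$ and $\lambda=\lambda_w$. By (2) and (5),
$$\|u\|\lesssim A^2/\tau,\qquad|\lambda(u)|\le A,\qquad\|\lambda\|\lesssim A.$$
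Form one class from the points with $\|u\|\le1$, and another from the remaining points with $\|\lambda\|\le\tau$. Divide the rest into $O(\mathcal L^C)$ classes in which
$$\|u-u'\|\le\eta\|u\|,\qquad\|\lambda-\lambda'\|\le\eta\|\lambda\|.$$
Here $\eta=c_0/A$, with $c_0$ small.

We claim that $Z:=|\lambda(u')|+|\lambda'(u)|\lesssim A^2$ within each class. This is clear for the first two classes. For the others, (5) gives $|\lambda(u')|\le AL_w(w')$. Adding the symmetric inequality, we get
$$Z\le2A+A\,|(\lambda-\lambda')(u-u')|.$$
Write $u'-u=\gamma u+y$ with $y\perp u$. Then $|\gamma|\le\eta$ and $\|y\|\le\eta\|u\|$. If $y\ne0$, then $u,y$ is an orthogonal basis of $\mathbb C^2$, and hence
$$\|\lambda\|\,\|y\|\le|\lambda(y)|+|\lambda(u)|\le Z+3A.$$
It follows that $|(\lambda-\lambda')(u-u')|\le\eta(2Z+4A)$. For small $c_0$ we conclude that $Z\lesssim A$, and the claim is proved.

Consequently $L_w(w')\lesssim A^2$, and (5) gives $|u'|_w\lesssim A^3$. This proves the first assertion. The second follows from it by (2). ∎

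*Proof of Proposition 8.* Fix $s$ with $n/(2n+1)<s<1/2$. On the support of the kernel, $\delta(z)\le(1+A)\delta(w)$. So Proposition 5 shows that $H=H_{A,\tau}$ and $H^*$ have norm at most $\alpha=A^C\tau^s$ on $X^2$. By (9), Lemma 9 applies to either operator, with $U$ the same operator with parameter $4A$. It remains to find $\beta$ in (14).

*The case $1<p<2$.* The values of $H\varphi$ on $T(w_0)$ depend only on the values of $\varphi$ in $w_0+C_RAE_{w_0}$. By (2), the radial projection of this part of $D$ lies in a set of the same form. The $X^2$ bound and (13) therefore give $\beta\lesssim A^n\alpha$. Thus $H$ has norm $\lesssim A^C\tau^s$ on $X^{p'}$, and we dualize.

*The case $2<p\le2+1/n$.* The values of $H^*G$ on $T(w_0)$ depend only on the values of $G$ in $w_0+C_R(A^2/\tau)E_{w_0}$. So $\beta\lesssim(A^2/\tau)^n\alpha$, and
$$\|H^*\|_{X^p\to X^p}\lesssim A^C\tau^{\,s-n(1-2/p)}.$$
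The exponent is positive, since $1-2/p\le1/(2n+1)$.

*The case $n=2$, $2<p<\infty$.* It suffices to prove (14) for $H^*$ with $\beta\lesssim\mathcal L^C$. Let $\|G\|_{X^\infty}\le1$. By Cauchy-Schwarz and Lemma 10,
$$\int_{T(w_0)}|H^*G|^2d\omega\lesssim\mathcal L^C\int|G(w)|^2\Big(\int_{T(w_0)}k_{A,\tau}(w,z)\,dz\Big)d\omega(w).\tag{15}$$
Put $Q_w=E_{w_0}+E_w$. John's theorem gives $|E\cap E'|\,|E+E'|\approx|E|\,|E'|$ for symmetric convex bodies. So the inner integral is
$$\lesssim A^N\,|E_{w_0}\cap E_w|/v(w)\lesssim A^N\,v(w_0)/|Q_w|.\tag{16}$$

We show that only a few essentially different sets $Q_w$ occur. Suppose that $k_{A,\tau}(w,z)\ne0$, and that $tz\in B(w_0)$ with $0\le t\le1$. Put $\hat w=tw$. Since each $\ell_\xi$ is affine,
$$|tz-\hat w|_{\hat w}\le A,\qquad\theta(tz,\hat w)\ge\theta(z,w).$$
Hence $\hat w\in\mathcal W_{3A}(w_0)$. Also $1-t\le\min(\delta(\hat w),2\delta(w_0))$, so by (2)
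$$Q_w\subset C_RA\,E_{\hat w},\qquad\delta(\hat w)\le2\delta(w_0)+\delta(w).$$

Let $x$ be a fixed representative of the class of $\hat w$ given by Lemma 10. Let $\rho$ be the least power of $2$ with $Q_w\subset\rho\mathbb B$. Since $E_w\subset C_R(A/\tau)E_{w_0}$, only $O(\mathcal L^C)$ pairs $(x,\rho)$ occur. For suitable constants, the set
$$Q=C_RA^C(E_x\cap\rho\mathbb B)$$
contains $Q_w$.

Now $E_x$ lies in a complex slab $\{|\langle\xi,u\rangle|\le R\delta(x)\}$ with $|\xi|=1$. Thus $|Q|\lesssim A^C\delta(\hat w)^2\rho^2$. On the other hand, $Q_w$ contains a ball of radius $\delta(\hat w)/2$ and a complex disc of radius $\rho/2$. Hence $|Q|\lesssim A^C|Q_w|$.

The points $w$ belonging to a given pair $(x,\rho)$ project radially into $w_0+C_RAQ$. By (13), the integral of $|G|^2d\omega$ over them is $\lesssim A^C|Q|/\delta(w_0)$. By (16), their contribution to the integral on the right of (15) is therefore
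$$\lesssim A^Cv(w_0)/\delta(w_0)\approx A^C\nu(P(w_0)).$$
Summing over the pairs completes the proof. ∎

## 7. Proof of Theorem 2

For $G\ge0$ put
$$\mathcal HG(z)=\delta(z)\int\frac{G(w)\,d\omega(w)}{v(w)\,(1+|z-w|_w)^{\kappa-n}}.$$
Then $\mathcal H\lesssim\sum A^{n-\kappa}H^*_{A,\tau}$, the sum being over dyadic $A\ge2$ and $\tau\le1$. Fix $\kappa>n+C$, with $C$ as in Proposition 8. Then $\mathcal H$ is bounded on $X^p$ for every $p$ in the theorem. By (2),
$$\mathcal HG(z')\approx\mathcal HG(z)\qquad\text{for }z'\in B(z).\tag{17}$$

We use two facts from one variable. Each slice $D_e=\{\lambda:\lambda e\in D\}$, $|e|=1$, is a star-like Lipschitz domain with constants controlled by $R$. For $\zeta\in bD_e$ define the cone, maximal function and area integral by
$$\Gamma(\zeta)=\bigcup_{0\le t<1}\Big\{|\lambda-t\zeta|<\frac{1-t}2\Big\},\qquad\mathcal N\Phi=\sup_\Gamma|\Phi|,\qquad\mathcal A\Phi=\Big(\int_\Gamma|\Phi'|^2\Big)^{1/2}.$$
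For $1<p<\infty$, with constants depending only on $p$ and $R$:

- The Cauchy integral $\Phi$ of $f\in L^p(bD_e)$ satisfies $\|\mathcal N\Phi\|_p\lesssim\|f\|_p$ ([C], [CMM]).
- If $\Phi$ is holomorphic and $\Phi(0)=0$, then $\|\mathcal N\Phi\|_p\approx\|\mathcal A\Phi\|_p$. When these are finite, $\Phi$ has non-tangential limits almost everywhere ([D], [JK]).

Given $f\in L^p(bD)$, put $G=\delta\,|\mathcal R\tilde f|$. On a slice, the function $\Phi(\lambda)=\lambda\tilde f(\lambda e)$ has derivative $\mathcal R\tilde f(\lambda e)$. The mean value inequality on the discs that make up $\Gamma(\zeta)$ gives $\mathcal SG\lesssim\mathcal A\Phi$. Averaging over the slices, we get
$$\|G\|_{X^p}\lesssim\|f\|_p.$$

Next let $\Psi(\lambda)=\lambda\,\mathbf Cf(\lambda e)$. By (6),
$$\Psi'(\lambda)=\int_DK(\lambda e,w)\,\mathcal R\tilde f(w)\,dw.$$
So $\delta|\Psi'|\lesssim\mathcal HG$ by (4). The part of $\Gamma(\zeta)$ where $1-t\approx2^{-k}$ has area $O(4^{-k})$, and by (17) $\mathcal HG$ is comparable to a constant there. Hence $\mathcal A\Psi\lesssim\mathcal S(\mathcal HG)$.

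The maximum principle on $|\lambda|\le1/4$ shows that $\sup_t|\mathbf Cf(t\zeta e)|\le4\,\mathcal N\Psi(\zeta)$. Averaging over the slices once more,
$$\Big\|\sup_t|\mathbf Cf(t\,\cdot)|\Big\|_p\lesssim\|\mathcal HG\|_{X^p}\lesssim\|G\|_{X^p}\lesssim\|f\|_p.$$

The radial limits exist almost everywhere on almost every slice. By dominated convergence they form the $L^p$ limit of the dilates $\mathbf Cf(t\,\cdot)$, and so define an element of $H^p(bD)$. By (7) and density, the resulting operator is the identity on $H^p(bD)$. ∎

## 8. A counter-example for large $p$

Let $n\ge3$, and put
$$\Omega=\{y\in\mathbb R^n:\ y_1>|y'|\},\qquad T=\mathbb R^n+i\Omega,\qquad D=T\cap\mathbb B.$$

**Theorem 11.** *If $3+4/(n-2)<p<\infty$, there is no bounded projection of $L^p(bD,d\sigma)$ onto $H^p(bD)$.*

Békollé [Be] proved a related result for the Shilov boundary of the Lie ball. We combine the scaling idea of [LS3] with the classical device of averaging a projection over a group. The role of the wave equation is familiar from the theory of Bergman spaces on $T$; see [BBGR].

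*Proof.* Let $e=(1,0,\dots,0)$ and $\Delta(z)=-z_1^2+z_2^2+\dots+z_n^2$. The function
$$F(z)=\Delta(z+ie)^{-(n-2)/2}$$
is bounded and holomorphic on $T-ie/2$, and it solves the wave equation. Boundedness on the tube places the Fourier spectrum of $x\mapsto F(x+iy)$ in $\overline\Omega$. The wave equation then places it in $b\Omega$.

Put $a=p(n-2)/2$. Our hypothesis says that $a-n/2>n-1$. For $a>n-1$ one has the classical formula (see [BBGR])
$$\int_{\mathbb R^n}|\Delta(x+iy+ie)|^{-a}dx=c_a\big((1+y_1)^2-|y'|^2\big)^{n/2-a},\qquad y\in\overline\Omega.$$
The right side is integrable both over $\Omega$ and over $b\Omega$. So $F\in L^p(T)$ and $F\in L^p(bT)$. We may therefore choose $\rho_k\to\infty$ so that, for every $b\in\mathbb Q^n$, the $L^p$ norm of $F(\cdot+b)$ on $T\cap\{|z|=\rho_k\}$ tends to zero.

Suppose that a bounded projection exists. Dilation gives projections $\Pi_k$, all of the same norm, for the domains $\rho_kD$. On a convex domain, comparison with supporting half-spaces bounds the Poisson kernel at $z$ by $C\,d(z)^{1-2n}$, where $d$ is the distance to the boundary. So each $u\in H^p$ extends holomorphically, with
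$$|u(z)|\le C\,d(z)^{(1-2n)/p}\|u\|_p.\tag{18}$$

For $f\in L^p(bT)$, let $f_k$ equal $f$ on $bT\cap\rho_k\mathbb B$ and zero on the rest of $b(\rho_kD)$. Let $Q_0f(z)$ be the limit of $\Pi_kf_k(z)$ along a fixed free ultrafilter. Then $Q_0$ is linear, and $Q_0f$ is holomorphic on $T$ and satisfies (18) with $\|f\|_p$ on the right. The operator $Q_0$ reproduces the rational translates of $F$, and hence all its real translates.

Let $Qf(z)$ be an invariant mean, over $b\in\mathbb R^n$, of $Q_0\big(f(\cdot+b)\big)(z-b)$. The operator $Q$ has the properties just listed. It also commutes with real translations, and so with convolutions in $x$.

For $\epsilon>0$ let $f_\epsilon=e^{-i\epsilon x_1}F|_{bT}$. Its spectrum in $x$ lies in $b\Omega-\epsilon e$, so the same is true of $Qf_\epsilon(\cdot+ie)$. But $Qf_\epsilon$ is bounded and holomorphic on $T+ie/2$, so this spectrum also lies in $\overline\Omega$. The two sets are disjoint, and therefore $Qf_\epsilon(ie)=0$.

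Since $f_\epsilon\to F$ in $L^p(bT)$ as $\epsilon\to0$, we obtain $F(ie)=0$, a contradiction. ∎
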